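\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\sech}{sech}

\title{The Korteweg--de Vries Hierarchy and Long Water-Waves:\\
All Orders and All Positive Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We justify the multiple time description of long surface waves by the complete Korteweg--de Vries hierarchy. For every $N$-soliton solution of the hierarchy, we construct a solution of the full water-wave equations which has it as leading term. This solution has a secular-free expansion to all orders, with remainders bounded uniformly in space and for all $t\ge0$, collisions included. For $N\ge2$ the variables proposed by Kraenkel, Manna and Pereira suffice through the second correction and fail at the third, where an explicit counter-propagating wave appears. We prove that one additional space scale then suffices at every order.
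\end{abstract}

\section{Introduction}

A year after the Korteweg--de Vries (KdV) equation was solved by inverse scattering \cite{ggkm}, Lax \cite{lax} placed it in an infinite family of commuting flows. Kraenkel, Manna and Pereira \cite{kmp} proposed a physical role for the higher members of this family. The leading amplitude of a water wave of height $\ep$ should obey the $n$th flow in the time $\tau_{2n+1}=\ep^{n+1/2}t$, and a proper normalization of the flows should remove the secular terms of the perturbation series. They carried this out formally for the first correction, and related it to the velocity renormalization of Kodama and Taniuti \cite{kota}. They asserted, without proof, that the procedure extends to all orders and to several solitons.

Later formal work linked the normalizations to the linear dispersion relation and treated model equations \cite{kmp2,leblond}. It also revealed two difficulties. Kodama's normal form meets obstacles to integrability from the second correction on \cite{kodama,hk}. Moreover, Marchant \cite{marchant} found that unidirectional propagation is incompatible with mass conservation at third order, and introduced left-moving waves to resolve the conflict; the responsible nonlocal term is displayed in \cite{bs}.

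For the Euler equations, error estimates are available for KdV \cite{craig,sw}, for its first correction \cite{wright}, and for a normal form containing the fifth-order flow \cite{bambusi}. They hold for $t=O(\ep^{-3/2})$. On such an interval $\tau_5,\tau_7,\dots$ all tend to zero, so no higher flow is followed on its own time scale. Longer intervals have been reached for model equations, see for instance \cite{hj}. Ming, Rousset and Tzvetkov \cite{mrt} constructed water waves asymptotic to a sum of solitary waves, with strong surface tension and widely separated crests.

We will prove here an error estimate which involves all the flows, holds at every order, and is uniform on $0\le t<\infty$. It concerns pure gravity waves whose leading term is an arbitrary $N$-soliton. We will also determine exactly how far the form of expansion proposed in \cite{kmp} is correct for these waves.

The main analytical point is that the linearized Euler equations grow arbitrarily slowly on the scale of $\tau_3$. We obtain this from Kato's local smoothing argument \cite{kato} and a comparison with the linearized KdV equation. The idea of building a multi-soliton from $t=+\infty$ comes from \cite{martel,mrt}. KdV estimates were transferred to a single solitary water wave, in weighted spaces, by Pego and Sun \cite{ps}.

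Section II sets up the equations, and section III introduces the hierarchy and states the result. Section IV treats one solitary wave. The higher order terms for $N$ solitons are constructed in section V, and the counter-propagating wave is computed in section VI. Sections VII and VIII pass from the expansion to exact solutions. Section IX contains some final remarks.

\section{The Multiple Scale Formalism in Surface Variables}

We take gravity and depth equal to one. Let $\zeta(x,t)$, $x\in\R$, be the elevation, $\psi$ the velocity potential at the surface, and $G(\zeta)$ the Dirichlet--Neumann operator. The irrotational Euler equations read \cite{lannes}
\begin{equation}\label{ww}
\zeta_t=G(\zeta)\psi,\qquad \psi_t+\zeta+\tfrac12\psi_x^2-\tfrac12(1+\zeta_x^2)B^2=0,
\end{equation}
where
\[
B=\frac{G(\zeta)\psi+\zeta_x\psi_x}{1+\zeta_x^2},\qquad V=\psi_x-B\zeta_x
\]
are the vertical and horizontal velocities at the surface. With $D=-i\p_x$ we put
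\[
m=\Big(\frac{\tanh D}{D}\Big)^{1/2},\qquad L=\p_xm,\qquad q=L\psi,\qquad U=(\zeta,q).
\]
The symbol $\lesssim$ will hide constants independent of $\ep$ and $t$.

We need a convenient formula for $G$. Parametrize the fluid by $(x,z+(1+z)\zeta)$, $-1<z<0$. The Dirichlet integral becomes $\iint\nabla\phi\cdot(I+p)\nabla\phi$, with
\[
p=\begin{pmatrix}\zeta&-(1+z)\zeta_x\\ -(1+z)\zeta_x&\dfrac{(1+z)^2\zeta_x^2-\zeta}{1+\zeta}\end{pmatrix}.
\]
For $\zeta=0$ the gradient of the harmonic extension of $\psi$ is $Eq$, where $E$ is the isometric multiplier
\[
E(k)=\frac{(\cosh k(1+z),\,-i\sinh k(1+z))}{m(k)\cosh k}\in L^2(-1,0)^2 .
\]
Let $\Pi$ be the orthogonal projection onto gradients of functions vanishing at $z=0$. Its symbol is $d_k(k^2-\p_z^2)^{-1}d_k^*$, where $d_k=(ik,\p_z)$ and $-\p_z^2\ge\pi^2/4$ has a Dirichlet condition at the top and a Neumann condition at the bottom. The minimizer of the Dirichlet integral satisfies $(I+\Pi p)\nabla\phi=Eq$. Hence, for small $\zeta$,
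\begin{equation}\label{M}
G(\zeta)=-L(1+M)L,\qquad M=M^*=E^*p\,(I+\Pi p)^{-1}E .
\end{equation}
The symbols $E,E^*,\Pi,m^{\pm1}$ extend holomorphically to $|\mathrm{Im}\,k|\le1$. There the $j$th derivatives of the first three are $O(\langle k\rangle^{-j})$, and those of $m^{\pm1}$ are $O(\langle k\rangle^{\mp1/2-j})$.

Equations (\ref{ww}) now take the form
\begin{equation}\label{F}
\cF(U)\equiv U_t+\p_x\Phi(U)=0,\qquad
\Phi=m\Big((1+M)q,\ \zeta+\tfrac12\psi_x^2-\tfrac12(1+\zeta_x^2)B^2\Big).
\end{equation}
By (\ref{M}), $\Phi$ is a power series whose $j$-linear term $\Phi_j$ is made of products, derivatives and the above multipliers. Since $H^s$ is an algebra, for $s\ge2$ we have
\begin{equation}\label{multi}
\|e^{bx}\Phi_j(U_1,\dots,U_j)\|_{H^s}\le C_s^j\prod_i\|e^{b_ix}U_i\|_{H^{s+2}},\qquad b=\sum b_i,\quad\sum|b_i|\le1 .
\end{equation}

The slow variables are
\[
\xi=\ep^{1/2}(x-t),\qquad \tau_{2n+1}=\ep^{n+1/2}t\quad(n\ge1),\qquad\tau\equiv\tau_3 .
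\]
Estimate (\ref{multi}) also holds with $\xi$ in place of $x$, uniformly in $\ep\le1$. Replacing the multipliers by their Taylor series turns $\Phi$ into a series of differential monomials. By reflection symmetry each monomial has an even number of derivatives, so only integer powers of $\ep$ occur when $U\sim\ep$ and $\p_x\sim\ep^{1/2}$. From $G=G_0+D\zeta D-G_0\zeta G_0+\cdots$, $G_0=D\tanh D$, and from $G=D\tanh((1+\zeta)D)$ for constant $\zeta$, we get
\begin{equation}\label{Phi}
\begin{aligned}
\Phi^\zeta&=mq+\zeta q+(\zeta q_x)_x-\tfrac16\zeta q_{xx}+O(\ep^4),\\
\Phi^q&=m\zeta+\tfrac12q^2-\tfrac12q_x^2-\tfrac16qq_{xx}+\tfrac1{12}(q^2)_{xx}+O(\ep^4).
\end{aligned}
\end{equation}
Write $\zeta=\ep(r+l)$, $q=\ep(r-l)$ and $\cF_\pm=\frac12\ep^{-5/2}(\cF^\zeta\pm\cF^q)$. In the variables $(\xi,\tau)$,
\begin{align}
\cF_+&=r_\tau+\p_\xi\big[\tfrac16r_{\xi\xi}+\tfrac34r^2-\tfrac12rl-\tfrac14l^2+O(\ep)\big],\label{Fp}\\
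\cF_-&=l_\tau-\frac2\ep\,l_\xi+\p_\xi\big[-\tfrac16l_{\xi\xi}+\tfrac14r^2+\tfrac12rl-\tfrac34l^2+O(\ep)\big].\label{Fm}
\end{align}

\section{The Korteweg--de Vries Hierarchy and the Main Result}

We normalize the hierarchy by
\begin{equation}\label{hier}
\frac{\p\zeta_0}{\p\tau_{2n+1}}=\alpha_n\big(\p_\xi^2+6\zeta_0+3\zeta_{0\xi}\p_\xi^{-1}\big)^n\zeta_{0\xi},
\qquad \sum_{n\ge1}\alpha_nz^{2n}=1-\Big(\frac{\tan z}{z}\Big)^{1/2}.
\end{equation}
Thus $\alpha_1=-1/6$ gives the KdV equation, $\alpha_2=-19/360$ is the value found in \cite{kmp}, and $\alpha_3=-55/3024$. All $\alpha_n$ are negative, because $\log(\tan z/z)$ has positive coefficients in $z^2$.

Fix $0<k_1<\dots<k_N$ and real numbers $x_1,\dots,x_N$. The $N$-soliton solution of (\ref{hier}) is \cite{hirota,newell}
\begin{equation}\label{nsol}
\zeta_0=\frac43\p_\xi^2\log\sum_{I\subset\{1,\dots,N\}}\ \prod_{\substack{i,j\in I\\ j<i}}A_{ij}\prod_{i\in I}e^{-\theta_i},
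\qquad\theta_j=k_j\xi+\sum_{n\ge1}\alpha_nk_j^{2n+1}\tau_{2n+1}-x_j,
\end{equation}
with $A_{ij}=(k_i-k_j)^2/(k_i+k_j)^2$. For the physical values of the slow times the series converges when $\ep k_j^2<\pi^2/4$, and
\[
\theta_j=k_j\ep^{1/2}(x-c_jt)-x_j,\qquad c_j^2=\frac{\tan(k_j\ep^{1/2})}{k_j\ep^{1/2}} .
\]
We write $u^\ep(\xi,\tau)$ for $\zeta_0$ at these times. It is smooth in $\ep$ down to $\ep=0$, and $u^0$ solves KdV. Put
\[
\vartheta_j=\theta_j-\sum_{i>j}\log A_{ij},\qquad u_j^\ep=\frac{k_j^2}3\sech^2\frac{\vartheta_j}2,\qquad\rho=\sum_j\sech\frac{\vartheta_j}4 .
\]
The crest $\xi_j(\tau)$ of $u^\ep_j$ moves with velocity $\nu_j+O(\ep)$, where $\nu_j=k_j^2/6$.

For large $\tau$, in the zone closest to $\xi_j$, the sum in (\ref{nsol}) equals a constant times
\[
\prod_{i>j}e^{-\theta_i}\,(1+e^{-\vartheta_j})\Big(1+O\Big(\sum_{i\ne j}e^{-|\theta_i|}\Big)\Big).
\]
We can therefore fix $\gamma>0$, depending only on the $k_j$, such that for small $\ep$ and $\tau\ge0$
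\begin{equation}\label{sep}
\Big|u^\ep-\sum_ju^\ep_j\Big|\lesssim e^{-2\gamma\tau}\rho^2,\qquad e^{-k_1|\xi_i-\xi_j|/4}\lesssim e^{-2\gamma\tau}\quad(i\ne j).
\end{equation}
The first bound also holds for all derivatives with respect to the phases.

Let $\cA$ be the space of functions $A(\xi,\tau)$ such that $e^{\gamma\tau}A$ is a Schwartz function on $\R\times[0,\infty)$. Let $\cB$ be the space of functions $F(X,\tau)$ such that $e^{\gamma(\tau+X/2)}F$ is a Schwartz function on $[0,\infty)^2$. Fix a smooth step $H$, with $H=0$ for $\xi\le0$ and $H=1$ for $\xi\ge1$.

\begin{theorem}
There are polynomials $Z_n$ with $Z_n(0)=0$, and functions $A_n\in\cA$, $F_n\in\cB$, $n\ge1$, all independent of $\ep$, with the following property. For each integer $s\ge2$ and all sufficiently small $\ep$, the water-wave equations have a solution $(\zeta,q)\in C_b([0,\infty);H^s)$ such that:

{\rm(i)} For every $J\ge0$ and $0\le j\le s$, as $\ep\to0$,
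\begin{equation}\label{main}
\sup_{x\in\R,\ t\ge0}\Big|\p_\xi^j\Big(\frac\zeta\ep-\sum_{n=0}^J\ep^n\zeta_n\Big)\Big|=O(\ep^{J+1}),
\end{equation}
where $\zeta_0$ is the solution {\rm(\ref{nsol})} of the whole hierarchy and, for $n\ge1$,
\begin{equation}\label{zn}
\zeta_n=\sum_{i=1}^Nk_i^{2n+2}Z_n\Big(\sech^2\frac{\vartheta_i}2\Big)+A_n(\xi,\tau_3)+H(\xi)F_n(\ep\xi,\tau_3).
\end{equation}

{\rm(ii)} $F_1=F_2=0$, and $F_3(X,\tau)=f(\tau+X/2)$ with
\begin{equation}\label{f}
f(\tau)=-\frac3{32}\int_\R(u^0_\xi)^3\,d\xi .
\end{equation}

{\rm(iii)} If $N=1$, all $A_n$ and $F_n$ vanish. If $N\ge2$, then $f\not\equiv0$, and no expansion of $\zeta/\ep$ with $\ep$-independent coefficients that are functions of $\xi,\tau_3,\tau_5,\dots$ alone has a uniform remainder $o(\ep^3)$.
\end{theorem}

Each $\zeta_n$ is bounded together with its derivatives, so no secular term is present. The phases $x_j$ are arbitrary, so all collisions may take place at positive times. Every flow matters in (\ref{main}): omitting the $n$th one displaces the crests by a finite fraction of their width when $\tau_{2n+1}=1$, and produces an error of order one.

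\section{Traveling Waves: the Renormalized Velocity to All Orders}

The existence of small solitary waves and the form of their expansion are classical \cite{fh,fenton}. We derive the precise version needed below. Let $\sigma=\sech^2(\theta/2)$, and let $H^s_*$ be the space of even functions $y(\theta)$ with $y\cosh(\theta/2)\in H^s$.

\begin{lemma}\label{sol}
For small $\mu>0$ there is a traveling wave $U=\mu\mathbf Z(\theta;\mu)$, $\theta=\mu^{1/2}(x-ct)$, with $c^2=\tan\sqrt\mu/\sqrt\mu$. As $\mu\to0$ it has an asymptotic expansion $\mathbf Z\sim\sum\mu^n\mathbf Z_n$ in every $H^s_*$. The components of $\mathbf Z_n$ belong to $\sigma\R[\sigma]$, and $\mathbf Z_0=\frac13\sigma\,(1,1)$.
\end{lemma}

\begin{proof}
Map a strip of unit depth conformally onto the fluid. Let $Y(x')$ be the elevation as a function of the conformal abscissa, and $K=D\coth D$. Then $dx/dx'=1+KY$ and $\psi=c(x-x')$. It suffices to find a small solution of Babenko's equation \cite{babenko}
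\[
(c^2K-1)Y=YKY+\tfrac12K(Y^2).
\]
Indeed, this equation says that $(c^2-2Y)(1+KY-iY')$ is the boundary value of a holomorphic function which is real on the bottom and tends to $c^2$. Its product with $1+KY+iY'$ is real on both boundaries, and hence equals $c^2$. This is Bernoulli's condition.

Put $Y=\mu y(\mu^{1/2}x')$ and $T_\mu=(c^2K-1)/\mu$, so that
\begin{equation}\label{bab}
y=T_\mu^{-1}\big(yKy+\tfrac12K(y^2)\big).
\end{equation}
Let $\kappa$ be the scaled wave number. By the choice of $c$, the symbol $T_\mu(\kappa)$ vanishes at $\kappa=\pm i$. It equals $1+\kappa^2$ times a function of $(\mu,\mu\kappa^2)$ which is holomorphic near the origin, with value $1/3$ there. Using also $k\coth k-1\gtrsim|k|$ for real $k$ away from zero, we obtain
\[
|T_\mu(\kappa)|\gtrsim\min\big(\langle\kappa\rangle^2,\mu^{-1/2}\langle\kappa\rangle\big),\qquad|\mathrm{Im}\,\kappa|\le\tfrac12 .
\]
Hence $T_\mu^{-1}\to3(1-\p^2)^{-1}$ in the norm of operators $H_*^{s-1}\to H_*^s$, while $K\to1$ in the norm of operators $H^s_*\to H_*^{s-1}$.

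The limit of (\ref{bab}) is $y=\frac92(1-\p^2)^{-1}y^2$, solved by $\sigma/3$. Its linearization $1-3(1-\p^2)^{-1}\sigma$ is a compact perturbation of the identity. It is invertible on $H_*^s$, because the only decaying null function $\sigma'$ is odd. The implicit function theorem gives a locally unique solution $y$, and shows that any nearby approximate solution differs from $y$ by at most a constant times its residual.

It remains to find a formal solution $\sum\mu^ny_n$. From $\p^2\sigma^j=j^2\sigma^j-j(j+\frac12)\sigma^{j+1}$ we see that $\p^2$ preserves $\sigma\R[\sigma]$ and that $1-\p^2$ maps this space into $\sigma^2\R[\sigma]$. Every Taylor coefficient of $T_\mu$ contains the factor $1-\p^2$. The equation at order $n$ therefore reads $(1-\p^2-3\sigma)y_n=g_n$ with $g_n\in\sigma^2\R[\sigma]$. Now
\[
(1-\p^2-3\sigma)\sigma^j=(1-j^2)\sigma^j+(j+2)(j-\tfrac32)\sigma^{j+1},
\]
so this operator is a bijection from $\sigma\R[\sigma]$ onto $\sigma^2\R[\sigma]$. This determines $y_n$.

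Finally, the change from $x'$ to $x$ is a near-identity shift whose coefficients are odd polynomials in $\tanh(\theta/2)$. The product of such a polynomial with $\p$ preserves $\sigma\R[\sigma]$. The expansion thus passes to $\zeta$, to $\psi_x=cKY/(1+KY)$, and to $q=m\psi_x$.
\end{proof}

This computation also explains (\ref{hier}). With any other series for $c$, some $g_n$ would contain a nonzero multiple of $\sigma$. Since $(1-\p^2-3\sigma)(\sigma+\frac12\theta\sigma')=-\sigma$, the secular term $\theta\sigma'$ of \cite{kota} would appear.

From now on $Z_n$ is the first component of $\mathbf Z_n$, and
\[
S_j=\ep k_j^2\,\mathbf Z(\vartheta_j;\ep k_j^2)
\]
is the exact solitary wave attached to the $j$th soliton.

\section{Higher Order Terms: the Elimination of Secularities for $N$ Solitons}

The corrections are governed by the operator
\[
\cK_\ep v=v_\tau+\tfrac16v_{\xi\xi\xi}+\tfrac32(u^\ep v)_\xi .
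\]
We first bound its solutions, using functionals of the kind introduced in \cite{mmt,martel}.

\begin{lemma}\label{kdv}
Let $\delta>0$, and let $\ep\ge0$ be small depending on $\delta$. If $\cK_\ep v=0$, then
\[
\|v(\tau)\|_{H^s}\le C_{s,\delta}\,e^{\delta|\tau-\tau'|}\|v(\tau')\|_{H^s}\qquad(\tau,\tau'\ge0,\ s=1,2,\dots).
\]
Moreover, for each $A\in\cA$ the equation $\cK_0v=A$ has a solution in $\cA$.
\end{lemma}

\begin{proof}
We drop the superscript $\ep$. On bounded time intervals the usual energy estimate suffices, so let $\tau$ be large. The operator $\mathcal H_j=-\frac16\p_\xi^2+\nu_j-\frac32u_j$ annihilates $u_j'$. Its quadratic form is coercive in $H^1$ on the orthogonal complement of $u_j$ and $u_j'$ \cite{weinstein}.

Choose a smooth positive function $\nu$, equal to $\nu_j$ near the point $\nu_j$ for each $j$, and constant near $\pm\infty$. Define
\[
Q(v)=\int\tfrac16v_\xi^2+\big(\nu(\xi/\tau)-\tfrac32u\big)v^2,\quad a_j=(v,u_j),\quad b_j=\frac{(v,u_j')}{\|u_j'\|^2},\quad v^\perp=v-\sum b_ju_j' .
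\]
Put $\eta=\ep+1/\tau$. By (\ref{sep}), $u_\tau+\nu u_\xi=O(\eta)$. Differentiation then gives
\begin{gather*}
\dot Q=-\tfrac32\int(u_\tau+\nu u_\xi)v^2+O(\tau^{-1})\|v\|_{H^1}^2=O(\eta)\|v\|^2_{H^1},\qquad \dot a_j=O(\eta)\|v\|,\\
\dot b_j=-\frac{(v,\mathcal H_ju_j'')}{\|u_j'\|^2}+O(\eta)\|v\|=O(\|v^\perp\|)+O(\eta)\|v\| .
\end{gather*}
In the last step we used that $\mathcal H_ju_j''$ is even about $\xi_j$.

We have $Q(v)=Q(v^\perp)+O(\eta)\|v\|_{H^1}^2$. Take a quadratic partition of unity in $\xi/\tau$, with one piece inside each plateau of $\nu$ and one piece away from the solitons. The coercivity of the $\mathcal H_j$ shows that, for a fixed large $C_0$ and for $\eta\ll\delta^3$, the functional
\[
\tilde Q=Q+C_0\sum a_j^2+\delta^2\sum b_j^2
\]
is comparable to $\|v^\perp\|_{H^1}^2+\delta^2\sum b_j^2$, with constants independent of small $\delta$. Consequently $|d\tilde Q/d\tau|\le C\delta\tilde Q$. After renaming $\delta$, this is the case $s=1$. For $s\ge2$ we use induction and the identity
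\[
\frac d{d\tau}\int(\p_\xi^sv)^2-3(2s+1)\,u\,(\p_\xi^{s-1}v)^2=O(\|v\|_{H^{s-1}}^2),
\]
in which the two terms $\int u_\xi(\p_\xi^sv)^2$ have cancelled.

For the last assertion take $\delta<\gamma$ and apply Duhamel's formula from $\tau=\infty$. This gives a solution for which $e^{\gamma\tau}\|v\|_{H^s}$ decreases faster than any power of $\tau$, for every $s$. Since $u^0$ is exponentially localized in $|\xi|\lesssim1+\tau$, the same decay holds for all Schwartz seminorms of $(u^0v)_\xi$. Now regard this term as a source for the Airy equation, whose group grows polynomially in those seminorms. Time derivatives are obtained from the equation. Hence $v\in\cA$.
\end{proof}

We call $A(\xi,\tau)+H(\xi)F(X,\tau)$, with $A\in\cA$, $F\in\cB$ and $X=\ep\xi$, a \emph{profile}, and $F$ its \emph{far part}. A family of functions is \emph{regular} if it has an asymptotic series $\sum_{n\ge0}\ep^nW_n$, with profiles $W_n$, in all the norms
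\[
\sup_{\tau\ge0}e^{\gamma\tau}\|\p_\xi^i\p_\tau^j\,\cdot\,\|_{L^2(d\xi)} .
\]
A \emph{soliton factor} is a derivative of an element of $\sigma\R[\sigma]$, evaluated at some $\vartheta_j$.

By Taylor's formula, a smooth function of $\ep\ge0$ with values in $\cA$ is regular. Differentiation in $\ep$ brings down only powers of $\xi$ and $\tau$. In view of (\ref{sep}), this criterion applies to:
\begin{itemize}
\item the difference $u^\ep-\sum u_j^\ep$;
\item the product of two soliton factors with different indices;
\item the product of a soliton factor with a profile;
\item the product of $HF(\ep\xi,\tau)$ with an element of $\cA$, and of $F(\ep\xi,\tau)$ with a smooth function of $\xi$ supported in $[0,1]$.
\end{itemize}
It follows that regular families are closed under differentiation, products, and multiplication by soliton factors.

We look for approximate solutions of the form
\begin{equation}\label{ansatz}
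U=\sum_jS_j+\ep\Big(u^\ep-\sum_ju_j^\ep\Big)(1,1)+\ep\sum_{n\ge1}\ep^n(r_n+l_n,\ r_n-l_n),
\end{equation}
with finitely many profiles $r_n,l_n$.

\begin{lemma}\label{reg}
For $U$ as in {\rm(\ref{ansatz})}, the residuals $\cF_\pm(U)$ are regular. Their series are obtained by formal substitution in $\cF_\pm(U)-\sum\cF_\pm(S_j)$.
\end{lemma}

\begin{proof}
Since $\cF(S_j)=0$, we may subtract $\sum\cF(S_j)$ and expand multilinearly. Every remaining term contains either a regular factor or two different waves $S_i$, $S_j$. In the second case we apply (\ref{multi}) with opposite weights $e^{\pm k_1\xi/2}$ on these two waves, and gain $e^{-k_1|\xi_i-\xi_j|/2}$. In both cases the term is $O(e^{-\gamma\tau})$.

The terms of degree larger than $J$ contribute $O(\ep^{J+1}e^{-\gamma\tau})$ to $\Phi$. In the finitely many others, replace the multipliers by Taylor polynomials and the $S_j$ by the expansions of Lemma~\ref{sol}. Both replacements are valid in the weighted norms, so the errors are $e^{-\gamma\tau}$ times an arbitrarily high power of $\ep$. What is left is a finite sum of products of the types listed above. Time derivatives are treated in the same way.
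\end{proof}

We can now choose the profiles. Start with $l_1=\frac18\big((u^0)^2-\sum(u_j^0)^2\big)$ and all others zero. By (\ref{Fp}), (\ref{Fm}) and the KdV equation, both residuals begin at order $\ep$. Suppose that, for some $n\ge1$, they begin with
\[
\cF_\pm=\ep^n(A_\pm+HF_\pm)+\cdots .
\]
Step $n$ consists in adding to $r$ and $l$ the terms
\[
\delta r=\ep^n(A+HF),\qquad \delta l=\ep^nH\tilde F+\ep^{n+1}\big(\tilde A+H\,b(\tau+X/2)\big),
\]
where $\tilde F(0,\tau)=0$. The terms of order $\ep^n$ in the residuals cancel if
\begin{align}
F_\tau&=-F_+,\qquad \tilde F_\tau-2\tilde F_X=-F_-,\label{e1}\\
\cK_0A&=-A_+-F(0,\tau)\big[\tfrac16H'''+\tfrac32(u^0H)_\xi\big],\label{e2}\\
2\p_\xi\big(\tilde A+b(\tau)H\big)&=A_--2\xi H'\tilde F_X(0,\tau)+\tfrac12\p_\xi\big[u^0(A+HF(0,\tau))\big].\label{e3}
\end{align}
Equations (\ref{e1}) have the solutions
\[
F=\int_\tau^\infty F_+(X,\tau')\,d\tau',\qquad \tilde F=\frac12\int_0^XF_-\Big(X',\tau+\frac{X-X'}2\Big)dX',
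\]
and both belong to $\cB$. Equation (\ref{e2}) has a solution in $\cA$ by Lemma~\ref{kdv}. The right-hand side of (\ref{e3}) belongs to $\cA$. Taking $2b(\tau)$ equal to its integral over $\xi$, we get $\tilde A\in\cA$ and $b(\tau+X/2)\in\cB$.

The construction therefore never stops, and $r_n,l_n$ are final after step $n$. We define $A_n+HF_n=r_n+l_n$, and denote by $U^J$ the approximation obtained after step $J$. Its residuals begin at order $\ep^{J+1}$. For $N=1$ the residuals vanish from the start, and so do all the profiles.

\section{The Third Correction: a Counter-Propagating Wave}

As long as no far part has been introduced, $F_\pm=0$, so that $F=\tilde F=0$ and $2b=\int A_-\,d\xi$. Since (\ref{Fm}) is in conservation form, $2b$ is then the coefficient of $\ep^n$ in $\frac d{d\tau}\int l\,d\xi$. At step 1 this coefficient is $\frac18\frac d{d\tau}\int(u^0)^2=0$.

At step 2 we know that $\cF_\pm=O(\ep^2)$. The following identities are understood for the coefficients of the expansion in $\ep$ at fixed $\tau$. By (\ref{Phi}), for $l=O(\ep)$ the term $O(\ep)$ inside the bracket of (\ref{Fm}) is $\frac14\ep r_\xi^2$, up to a $\xi$-derivative and $O(\ep^2)$. The KdV equation gives
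\[
(r^2)_\tau=-\p_\xi\big[r^3-\tfrac12r_\xi^2+\tfrac16(r^2)_{\xi\xi}\big]+O(\ep).
\]
Solving (\ref{Fm}) for $l$, we find
\[
l=\frac\ep8r^2+\frac{\ep^2}{32}\big(5r_\xi^2-r^3\big)+\ep^2\p_\xi(\cdots)+O(\ep^3).
\]
The energy $\frac12\int(\zeta^2+q(1+M)q)\,dx$ is conserved up to the residual. Hence $\frac d{d\tau}\int(r^2+\frac\ep2r^3)=O(\ep^2)$. Writing $u=u^0$, and using that KdV conserves $\int(u_\xi^2-3u^3)$, we obtain
\[
2b=\frac1{32}\frac d{d\tau}\int(5u_\xi^2-3u^3)=\frac18\frac d{d\tau}\int u_\xi^2=-\frac3{16}\int u_\xi^3 .
\]
Thus $b=f$. The coefficient $3/16$ agrees with the formal nonlocal term in \cite{bs}. The term $\ep^3Hf(\tau+X/2)$ contributes nothing to the far part of the residuals at order $\ep^3$, so step 3 adds no far part at that order. This proves (ii). Since $\tau+X/2=\frac12\ep^{3/2}(x+t)$, the term describes a wave of height $\ep^4$ moving to the left.

We show next that $f\not\equiv0$ for $N\ge2$. Suppose that $f$ vanishes for $\tau\ge0$. By analyticity it vanishes for all real $\tau$, and then $\int u_\xi^2$ and $\int u^3$ are constant. The identity
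\[
\frac d{d\tau}\int\xi u^2\,d\xi=\int\big(u^3-\tfrac12u_\xi^2\big)d\xi
\]
makes $\int\xi u^2$ an affine function of $\tau$. On the other hand, the $j$th soliton has $\int u_j^2=8k_j^3/27$. Between $\tau=-\infty$ and $\tau=+\infty$ it is displaced by $k_j^{-1}(\sum_{i>j}-\sum_{i<j})\log A_{ij}$. The intercepts of the two asymptotes of $\int\xi u^2$ therefore differ by
\[
\frac8{27}\sum_{j<i}(k_j^2-k_i^2)\log A_{ij}>0,
\]
a contradiction.

The rest of (iii) follows from (i). At $t=0$ all slow times vanish, and (\ref{main}) reads
\[
\zeta/\ep=\sum_{n\le3}\ep^nh_n(\xi)+\ep^3H(\xi)f(\ep\xi/2)+O(\ep^4),
\]
with $h_n$ independent of $\ep$. Suppose that also $\zeta/\ep=\sum_{n\le3}\ep^ng_n(\xi)+o(\ep^3)$ uniformly. Comparison at fixed $\xi$ gives $g_n=h_n$ for $n\le2$ and $g_3=h_3+Hf(0)$. Uniformity then forces $f$ to be constant on $[0,\infty)$. This is impossible, because $f$ decays and is not zero.

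\section{The Linearized Water-Wave Equations}

We return to the variables $(x,t)$ and introduce the norms
\[
\|R\|_{\cX^s}=\sup_{t\ge0}e^{\gamma\tau}\sum_{j=0}^2\|\p_t^jR\|_{H^{s-j}},\qquad
\|g\|_{\cY^s}=\sup_{t\ge0}e^{\gamma\tau}\sum_{j=0}^1\|\p_t^jg\|_{H^{s-j}} .
\]
Sections V and VI give, for every $s$ and $J'\ge J\ge1$,
\begin{equation}\label{app}
\|\cF(U^J)\|_{\cY^s}\lesssim\ep^J,\qquad\|U^{J'}-U^J\|_{\cX^s}\lesssim\ep^{J+5/4}.
\end{equation}

\begin{lemma}\label{lin}
Let $d$ be a sufficiently large integer. For every $s\ge2$ there is an exponent $\ell$ with the following property. If $\ep$ is small and $U=U^1+R$ with $\|R\|_{\cX^d}\le\ep^2$, the equation $D\cF(U)h=e$ has a unique solution $h\in\cX^s$, and
\begin{equation}\label{tame}
\|h\|_{\cX^s}\lesssim\ep^{-\ell}\big(\|e\|_{\cY^{s+d}}+\|R\|_{\cX^{s+d}}\|e\|_{\cY^d}\big),
\end{equation}
whenever the right-hand side is finite.
\end{lemma}

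The proof occupies the rest of this section. Here $\|\cdot\|$ is the norm of $L^2(dx)$, and $O(\cdot)$ for an operator refers to its norm on $L^2$.

\subsection*{A. Reduction and commutators}

The derivative of $G(\zeta)\psi$ in the direction $h_1$ is $-G(Bh_1)-(Vh_1)_x$ \cite{lannes}. Put $w=(h_1,h_2-L(Bh_1))$ and $g=(e_1,e_2-L(Be_1))$. For arbitrary $U$, the equation $D\cF(U)h=e$ then becomes
\begin{equation}\label{good}
w_t+\cL w=g,\qquad
\cL=\begin{pmatrix}\p_xV&L(1+M)\\ La&\p_xmVm^{-1}\end{pmatrix},\qquad a=1+B_t+VB_x ,
\end{equation}
where products denote compositions of operators.

We have $U=\ep u^\ep(1,1)+O(\ep^{7/4})$ in Sobolev norms. A nonlinear term contains one factor which is $O(\ep)$ as a multiplier and one which is $O(\ep^{3/4})$ in Sobolev norm. Since $B=-Lq$ and $V=m^{-1}q$ up to nonlinear terms, it follows that
\begin{equation}\label{size}
\zeta-\ep u^\ep,\quad V-\ep u^\ep,\quad a-1\quad\text{are }O(\ep^{7/4})\text{ in }H^{13},
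\end{equation}
and so are their first time derivatives. In particular $|V_x|+|p_t|\lesssim\ep^{3/2}\rho^2+\ep^{7/4}$.

Let $|v|_W=\int\langle k\rangle^{10}|\hat v|\,dk$. This norm is controlled by $H^{11}$, and $|\p_x^ju^\ep|_W+|\p_x^j\rho|_W\lesssim\ep^{j/2}$. Let $b$ be a scalar or operator-valued symbol of order $\beta\in[-1,1]$. Taylor's formula for $b(k)$ in the Fourier kernel, followed by Young's inequality, gives
\begin{equation}\label{comm}
\Big\|b(D)v-\sum_{j<J}\frac{D^jv}{j!}\,b^{(j)}(D)\Big\|_{H^s\to H^{s-\beta+J}}\lesssim|\p_x^Jv|_W\qquad(|s|\le2,\ 1\le J\le3).
\end{equation}
We apply this to each factor of the Neumann series (\ref{M}), noting that $p=\ep u^\ep\,\mathrm{diag}(1,-1)+O(\ep^{3/2})$ and $E(0)=(1,0)$. The result is
\begin{equation}\label{Mest}
\begin{gathered}
M=O(\ep),\qquad[M,\p_x]=O(\ep^{3/2}),\qquad M_t=E^*p_tE+O(\ep^{5/2}),\\
\|[M,v]\|_{H^{j-1}\to H^j}\lesssim\ep|v_x|_W\quad(j=0,1),\qquad
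\|(M-\ep u^\ep)v\|\lesssim\ep^{3/2}\|v\|+\ep\|v_x\|.
\end{gathered}
\end{equation}
Formula (\ref{comm}) also gives
\begin{equation}\label{transp}
\p_xmVm^{-1}=V\p_x+V_xb_0(D)+O(\ep^{7/4}),\qquad b_0=1+km'(k)/m(k),
\end{equation}
and $\|\rho\,b(D)v\|\lesssim\|\rho v\|+\ep^{1/2}\|v\|$ for every symbol $b$ of order zero.

To treat derivatives of $w$ at the same time, we fix an integer $s\ge0$ and consider
\begin{equation}\label{hom}
w_t+\cL_sw=0,\qquad\cL_s=\cL+sV_x\,\p_x(1+\p_x)^{-1}.
\end{equation}
We claim that its solutions satisfy
\begin{equation}\label{growth}
\|w(\tau_1)\|\lesssim e^{\gamma(\tau_2-\tau_1)/2}\|w(\tau_2)\|,\qquad0\le\tau_1\le\tau_2 .
\end{equation}
In this section $\tau_1,\tau_2$ denote two values of $\tau$. Consider a window $[\tau_2-T,\tau_2]\cap[0,\infty)$ with $T\ge1$, and let $\cM$ be the supremum of $\|w\|$ on it. All integrals in $\tau$ are taken over this window. The constants in $\lesssim$ do not depend on $T$ or $\tau_2$.

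\subsection*{B. The energy}

Let $\langle w,w'\rangle=(aw_1,w_1')+((1+M)w_2,w_2')$. This differs from the $L^2$ product by $O(\ep)$. The terms containing $L$ cancel in its time derivative, and (\ref{hom}) gives $\frac d{dt}\langle w,w\rangle=\Omega(w,w)$, where $\Omega$ is the symmetric form
\[
\begin{aligned}
\Omega(w,w)={}&\int(a_t+Va_x-aV_x)w_1^2+(M_tw_2,w_2)\\
&-2\big((1+M)w_2,\p_xmVm^{-1}w_2\big)-2s\big\langle V_x\p_x(1+\p_x)^{-1}w,w\big\rangle .
\end{aligned}
\]
We insert (\ref{transp}) and integrate by parts. The only delicate term is
\[
2(Mw_2,V\p_xw_2)=(w_2,[M,V\p_x]w_2)-(V_xMw_2,w_2),
\]
which is $O(\ep^{5/2})\|w\|^2$ by (\ref{Mest}). Together with (\ref{size}), this gives
\[
|\Omega(w,w)|\lesssim\ep^{3/2}\|\rho w\|^2+\ep^{7/4}\|w\|^2 .
\]
Therefore
\begin{equation}\label{energy}
\cM^2\lesssim\|w(\tau_2)\|^2+\int\|\rho w\|^2d\tau+\ep^{1/4}T\cM^2 .
\end{equation}

\subsection*{C. Short waves and left-moving waves}

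These components cross the solitons quickly, and so contribute little to the integral in (\ref{energy}). To prove this, let $\Theta=\int_{-\infty}^\xi\rho^2d\xi'$. This function is bounded, with $\Theta_x=\ep^{1/2}\rho^2$ and $\Theta_t=-\Theta_x+O(\ep^{3/2})$. We have
\[
\frac d{dt}\langle w,\Theta w\rangle=\Omega(w,\Theta w)+\big\langle w,(\Theta_t+[\cL_s,\Theta])w\big\rangle .
\]
By (\ref{Mest}) and (\ref{transp}), $[\cL_s,\Theta]=[L,\Theta]\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)+O(\ep^{3/2})$. Write $L=i\omega(D)$ with $\omega(k)=km(k)$. Two applications of (\ref{comm}) give
\[
[L,\Theta]=\Theta_x\omega'(D)-\tfrac i2\Theta_{xx}\omega''(D)+O(\ep^{3/2})=\ep^{1/2}\rho\,\omega'(D)\rho+O(\ep^{3/2}).
\]
With $w_\pm=\frac12(w_1\pm w_2)$ we arrive at
\[
\frac d{dt}\langle w,\Theta w\rangle=-2\ep^{1/2}\sum_\pm\big(\rho w_\pm,(1\mp\omega'(D))\rho w_\pm\big)+O(\ep^{3/2})\|w\|^2 .
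\]
The group velocity satisfies $0<\omega'\le1$ and $1-\omega'(k)\gtrsim\min(k^2,1)$.

Let $1\le\kappa\le\ep^{-1/2}$. Let $P$ be a smooth cutoff to $|k|\le2\kappa\ep^{1/2}$, equal to one for $|k|\le\kappa\ep^{1/2}$. Integrating over the window, we obtain
\begin{equation}\label{smooth}
\int\|\rho w_-\|^2d\tau\lesssim\ep T\cM^2,\qquad\int\|(1-P)\rho w_+\|^2d\tau\lesssim\kappa^{-2}T\cM^2 .
\end{equation}
Also $[P,\rho]=O(\kappa^{-1})$. We choose $\kappa^2=C_1T$ with $C_1$ a large constant, and then take $\ep$ small depending on $T$. Inequalities (\ref{energy}) and (\ref{smooth}) give
\begin{equation}\label{red}
\cM\lesssim\|w(\tau_2)\|+T^{1/2}\sup\|Pw_+\| .
\end{equation}

\subsection*{D. Long right-moving waves}

Fix $\tau_1$ in the window and a function $v$ with $\|v\|=1$. Let $\varphi(\xi,\tau)$ solve the adjoint equation
\[
\varphi_\tau+\tfrac16\varphi_{\xi\xi\xi}+\tfrac32u^\ep\varphi_\xi=0,\qquad\ep^{1/4}\varphi|_{\tau=\tau_1}=Pv .
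\]
Then $\cK_\ep\varphi_\xi=0$, and the norm of $\varphi$ in $L^2(d\xi)$ changes at a rate controlled by that of $\varphi_\xi$. Lemma~\ref{kdv}, with $\delta=\gamma/4$, gives $\|\varphi\|_{H^5(d\xi)}\lesssim\kappa^5e^{\delta T}$ on the window.

Put $\Psi=\ep^{1/4}\varphi\,(1,1)$. We use $\omega(k)=k-k^3/6+O(k^5)$, together with (\ref{size}), (\ref{comm}) and (\ref{Mest}). The additional term in $\cL_s^*\Psi$ is bounded by a multiple of $\|\p_x(V_x\Psi)\|$. We find, in $L^2(dx)$,
\[
\Psi_t-\cL_s^*\Psi=\ep^{7/4}\begin{pmatrix}\varphi_\tau+\frac16\varphi_{\xi\xi\xi}+u^\ep\varphi_\xi\\[2pt] \varphi_\tau+\frac16\varphi_{\xi\xi\xi}+2u^\ep\varphi_\xi\end{pmatrix}+O(\ep^{7/4})\|\varphi\|_{H^5(d\xi)} .
\]
The column equals $\frac12u^\ep\varphi_\xi\,(-1,1)$, and it pairs only with $w_-$. Since $\|\ep^{1/4}\varphi_\xi\|=\|\varphi_\xi\|_{L^2(d\xi)}$ and $|u^\ep|\lesssim\rho$,
\[
\Big|\frac d{d\tau}(w,\Psi)\Big|\lesssim\big(\|\rho w_-\|+\ep^{1/4}\|w\|\big)\kappa^5e^{\delta T}.
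\]
At time $\tau_1$ we have $(w,\Psi)=2(Pw_+,v)$. Integrating up to $\tau_2$ and using (\ref{smooth}), we get
\[
\|Pw_+(\tau_1)\|\lesssim\kappa^5e^{\delta T}\big(\|w(\tau_2)\|+\ep^{1/4}T\cM\big).
\]
For $\ep$ small depending on $T$, (\ref{red}) now yields $\cM\le CT^3e^{\delta T}\|w(\tau_2)\|$. Fix $T$ so that $CT^3\le e^{\delta T}$. Iteration over consecutive windows proves (\ref{growth}).

\subsection*{E. End of the proof of Lemma~\ref{lin}}

The system (\ref{good}) is symmetrized by $\langle\cdot,\cdot\rangle$, so it is solvable on bounded intervals by Friedrichs' regularization. We solve it backward from zero data at a large time, and let that time tend to infinity. Write $[w]_s=\sup_te^{\gamma\tau}\|w\|_{H^s}$. Duhamel's formula and (\ref{growth}) give $[w]_0\lesssim\ep^{-3/2}[g]_0$, and (\ref{growth}) gives uniqueness.

The operator $\cL$ equals $V\p_x$ plus an operator of order $1/2$. Hence $[\p_x^s,\cL]w$ equals $sV_x\p_x^sw$ plus lower order terms. Also $1-\p_x(1+\p_x)^{-1}$ has order $-1$. By Leibniz' rule and interpolation,
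\[
\big[(\p_t+\cL_s)\p_x^sw\big]_0\lesssim[g]_s+[w]_{s-1/2}+\|R\|_{\cX^{s+d_0}}[w]_0
\]
for a fixed $d_0$. We apply (\ref{growth}) to $\p_x^sw$. The term $[w]_{s-1/2}$ is absorbed by means of
\[
[w]_{s-1/2}\le\ep^2[w]_s+C\ep^{2-4s}[w]_0 .
\]
This bounds $[w]_s$. The derivatives $w_t,w_{tt}$ are read from (\ref{good}). They involve one time derivative of $e$ and at most two of $U$, and so does the passage from $w$ back to $h$. Choosing $d$ larger than the total loss of derivatives, we obtain (\ref{tame}). \qed

\section{From the Expansion to Exact Solutions}

We use Moser's form of the Newton iteration \cite{moser}. Fix $d\ge s+2$, where $s$ is the index in the Theorem, large enough for Lemma~\ref{lin}. Let $\ell$ be an exponent valid in (\ref{tame}) for all indices up to $31d$. We write $\|\cdot\|_j$ for the norm of $\cX^j$ or $\cY^j$.

For $U=U^1+R$ with $\|R\|_{3d}\le\ep^2$, Leibniz' rule and interpolation applied to the series for $\Phi$ give
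\[
\|\cF(U)\|_j\lesssim1+\|R\|_{j+d},\qquad\|D\cF(U)h\|_{2d}\lesssim\|h\|_{3d},\qquad\|D^2\cF(U)[h,h]\|_{2d}\lesssim\|h\|_{3d}^2 .
\]
Set $\lambda_0=\ep^{-\ell-1}$ and $\lambda_{n+1}=\lambda_n^{3/2}$, so that every constant times $\ep^{-\ell}$ is smaller than $\lambda_n$. Let $P_n$ be the cutoff to $|k|\le\lambda_n$. Fix $J>12d(\ell+1)$, and define $R_0=0$ and
\[
e_n=\cF(U^J+R_n),\qquad h_n=-D\cF(U^J+R_n)^{-1}e_n,\qquad R_{n+1}=R_n+P_nh_n .
\]
We claim that
\begin{equation}\label{ind}
\|e_n\|_{2d}\le\lambda_n^{-12d},\qquad1+\|R_n\|_{31d}\le\lambda_n^{6d}.
\end{equation}
For $n=0$ this follows from (\ref{app}). Suppose it holds up to $n$. Lemma~\ref{lin} gives
\[
\|h_n\|_d\le\lambda_n^{1-12d},\qquad\|h_n\|_{29d}\le\lambda_n^{1+6d}.
\]
The first bound implies $\|P_nh_n\|_{5d}\le\lambda_n^{-7d}$. Together with (\ref{app}), this keeps the iterates in the ball $\|U-U^1\|_{3d}\le\ep^2$. The second bound implies
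\[
1+\|R_{n+1}\|_{31d}\le\lambda_n^{9d}=\lambda_{n+1}^{6d}.
\]
Finally, $e_{n+1}$ equals $-D\cF\,(1-P_n)h_n$ plus a term quadratic in $P_nh_n$. Hence
\[
\|e_{n+1}\|_{2d}\lesssim\lambda_n^{-26d}\lambda_n^{1+6d}+\big(\lambda_n^{2d}\lambda_n^{1-12d}\big)^2 ,
\]
which is smaller than $\lambda_n^{-18d}=\lambda_{n+1}^{-12d}$ for small $\ep$. This proves (\ref{ind}).

Thus $U^J+R_n$ converges to an exact solution $U$ of (\ref{F}) on $t\ge0$, with $\|U-U^J\|_{5d}\lesssim\ep^{\ell+1}$.

This one solution has the expansion to every order. For $J'\ge J$ let $\Delta=U-U^{J'}$. By (\ref{app}), $\|\Delta\|_{5d}\lesssim\ep^{\ell+1}$. Expanding $\cF(U)=0$ about $U^{J'}$ and applying Lemma~\ref{lin}, we get
\[
\|\Delta\|_d\lesssim\ep^{-\ell}\big(\ep^{J'}+\|\Delta\|_{3d}^2\big)\lesssim\ep^{J'-\ell}+\ep^{-\ell}\|\Delta\|_d\|\Delta\|_{5d}.
\]
The last term is absorbed for small $\ep$, and so $\|\Delta\|_d\lesssim\ep^{J'-\ell}$. Since $J'$ is arbitrary, $\Delta$ and its first $s$ derivatives in $\xi$ can be made uniformly smaller than any given power of $\ep$. Inserting Lemma~\ref{sol} in (\ref{ansatz}) gives (\ref{main}) and (\ref{zn}). This proves (i) and completes the proof of the Theorem. \qed

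\section{Final Remarks}

The program of \cite{kmp} has been carried out, for $N$ solitons, at the level of the Euler equations. The leading amplitude obeys every flow of the hierarchy on its own time scale. The renormalized velocities sum to Stokes' relation $c^2=\tan\sqrt\mu/\sqrt\mu$, $\mu=\ep k_j^2$. The corrections are bounded at all orders. For one soliton the original variables are sufficient. For two or more they are sufficient through $\zeta_2$, and from $\zeta_3$ on one needs the scale $\ep\xi$ and no other.

There is no conflict with the obstacles of \cite{kodama,hk}. These concern corrections given by local or quasi-local expressions in $\zeta_0$. Our corrections $A_n$ are obtained by integration from $\tau=+\infty$, and they contain whatever radiation the collisions absorb. The symmetry $(x,t)\to(-x,-t)$ gives the corresponding theorem on $t\le0$. There the solitary waves come in pure, and the radiation and the wave (\ref{f}) are emitted.

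The Theorem concerns solutions selected by their behavior at one end of the time axis. It does not assert that arbitrary data close to $\ep\zeta_0$ obey (\ref{main}), nor that the series converges. It also leaves open the case in which $\zeta_0$ itself contains dispersive radiation, since the exponential separation (\ref{sep}) is then lost.

\end{document}
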